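\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Circ}{\mathbb S}
\newcommand{\forb}[1]{\mathrm{Forb}(#1)}
\newcommand{\cls}[1]{\overline{#1}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{The excluded minors for non-uniqueness in site percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that site percolation with $p\le 1/2$ on a locally finite graph with no infinite clique minor has either no infinite cluster or infinitely many. This extends a conjecture of Benjamini \& Schramm, recently proved by Glazman, Harel \& Zelesko, from planar graphs to every proper minor-closed class. We also answer a question of Benjamini, Curien \& Georgakopoulos: on these graphs, the Liouville property forces independent random walks to intersect.
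\end{abstract}

\section{Introduction}

This paper determines which minor-closed classes of graphs obey a basic law of planar percolation. In \emph{site percolation} with parameter $p$, each vertex of a graph is \emph{open} with probability $p$ and \emph{closed} otherwise, independently of the others. A \emph{cluster} is a component of the subgraph induced by the open vertices. Writing $K_\omega$ for the countably infinite complete graph, our main result is

\begin{theorem}\label{main}
Let $G$ be a locally finite graph with no $K_\omega$ minor, and let $p\le 1/2$. Then almost surely site percolation on $G$ has either no infinite cluster or infinitely many.
\end{theorem}

For planar $G$ and $p=1/2$ this is Conjecture~8 of Benjamini \& Schramm \cite{BS96}. It was proved for quasi-transitive planar graphs by Grimmett \& Li \cite{GL}, and for all planar graphs and all $p\le 1/2$ by Glazman, Harel \& Zelesko \cite{GHZ}. The latter proof relies on the cyclic order of the paths leaving a disc, and we know of no earlier result covering even the graphs with no $K_6$ minor. Every proper minor-closed class of countable graphs omits $K_\omega$, so Theorem~\ref{main} applies to all such classes, with the planar constant.

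Neither $K_\omega$ nor $1/2$ can be improved. Call a locally finite graph \emph{$p$-good} if it satisfies the conclusion of Theorem~\ref{main} at $p$. Let $\mathcal G_p$ be the class of countable graphs all of whose locally finite minors are $p$-good, and let $Q$ be the square grid on $\N\times\N$.

\begin{theorem}\label{thm ex}
The class $\mathcal G_p$ has exactly one excluded minor: $\mathcal G_p=\forb{K_\omega}$ for $0<p\le 1/2$, and $\mathcal G_p=\forb{Q}$ for $1/2<p<1$.
\end{theorem}

Theorem~\ref{main} also has consequences for finite graphs. Peled \cite{Peled} proved that the critical probability $p_c$ of a local limit of finite planar graphs is bounded below by a positive constant, and the constant was raised to $1/2$ in \cite{GHZ}. The same bound holds whichever minor we exclude.

\begin{corollary}\label{cor fin}
Let $H$ be a finite graph and let $p\le 1/2$.
\begin{enumerate}
\item[(i)] Almost surely, a local limit of finite graphs with no $H$ minor has no infinite cluster.
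\item[(ii)] For all $\Delta$ and $\delta>0$ there is an $m$ such that, in every finite graph with maximum degree at most $\Delta$ and no $H$ minor, the expected proportion of vertices in clusters of order greater than $m$ is at most $\delta$.
\end{enumerate}
\end{corollary}

\medskip
Benjamini \& Schramm posed their conjecture for planar graphs only, and we have not seen its minor-closed version in print. The corresponding question for random walks was asked by Benjamini, Curien \& Georgakopoulos \cite[Section~3]{BCG}. A graph is \emph{Liouville} if its bounded harmonic functions are constant. This is the case whenever two independent random walks intersect almost surely. They proved the converse for planar graphs, and asked whether it extends to graphs with an excluded minor. We show that it does, with no assumption on the size of the degrees.

\begin{theorem}\label{thm walk}
Let $G$ be a connected, locally finite graph with no $K_\omega$ minor, with arbitrary positive conductances on its edges. If $G$ is Liouville, then two independent random walks on $G$, started anywhere, almost surely have infinitely many vertices in common.
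\end{theorem}

\medskip
Our starting point is Georgakopoulos's treatment \cite{Geo} of graphs that are planar up to finitely many flaws. He shows that a countable graph embeddable into a compact surface is a union of finitely many planar subgraphs with finite pairwise intersections, and proposes this as a way of transferring theorems about planar graphs. Being $p$-good is unaffected by the deletion of finitely many vertices (Lemma~\ref{lem fin}), so his decomposition and \cite{GHZ} already give Theorem~\ref{main} for compact surfaces. We also borrow the recursion that drives his proofs: a family of finite obstructions either has infinitely many disjoint members, or concentrates on a critical vertex, which one sets aside before trying again.

In a graph with no $K_\omega$ minor the flaws need not be finite. By a theorem of Diestel \& Thomas \cite{DT}, such a graph is glued along a tree from pieces that are planar apart from finitely many vertices and one \emph{vortex}. The vortex may be infinite, and open and closed paths can cross each other in it infinitely often. Our main step is to reveal the percolation in the planar part first. What remains random can then be cut by sets of bounded size, and the above recursion applies to these sets. The planar theorem of \cite{GHZ} is used as a black box.

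We deal with the gluing in Section~\ref{sec flaws} and with the vortex in Section~\ref{sec vortex}, and deduce Theorems~\ref{main} and~\ref{thm ex} in Section~\ref{sec proof}. Corollary~\ref{cor fin} is proved in Section~\ref{sec finite}. Section~\ref{sec walk} proves Theorem~\ref{thm walk}, and needs no structure theory.

\section{Preliminaries}\label{prels}

Our graphs are simple and countable, and terms not defined here can be found in \cite{Diestel}. The branch sets of a minor may be infinite. We write $\forb{H}$ for the class of countable graphs with no $H$ minor. For a vertex set $X$, let $\partial X$ be the set of vertices outside $X$ that have a neighbour in $X$.

The number of infinite clusters of a graph $G$ is denoted by $N(G)$. Thus $G$ is $p$-good if and only if $1\le N(G)<\infty$ has probability $0$. Clearly a graph is $p$-good if all its components are. We will use the following case of \cite[Theorem~1]{GHZ}, in which no assumption is made on the accumulation points of an embedding.

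\begin{theorem}[\cite{GHZ}]\label{planar}
Every locally finite planar graph is $p$-good for every $p\le 1/2$.
\end{theorem}

\subsection{Two structure theorems}

Let $(V_t)_{t\in T}$ be a tree-decomposition of $G$. The \emph{torso} at $t$ arises from $G[V_t]$ by making $V_t\cap V_s$ complete for each neighbour $s$ of $t$. The decomposition has \emph{finite adhesion} if $V_s\cap V_t$ is finite for every edge $st$ of $T$, and $\liminf_n |V_{t_n}\cap V_{t_{n+1}}|<\infty$ for every ray $t_0t_1\ldots$ of $T$.

Let $\Circ$ be the boundary circle of the closed unit disc.

\begin{definition}\label{def np}
A graph is \emph{nearly planar} if, after deleting finitely many vertices, it can be written as $H_0\cup H_1$ so that the following hold for some $k\in\N$.
\begin{enumerate}
\item[(i)] $H_0$ is drawn in the disc without crossings, and meets $\Circ$ precisely in the vertex set $U:=V(H_0)\cap V(H_1)$. We order $U$ linearly by cutting $\Circ$ at a point outside $U$.
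\item[(ii)] There are sets $W_u\subseteq V(H_1)$, $u\in U$, with $u\in W_u$ and $|W_u|\le k$, such that each vertex and each edge of $H_1$ lies in some $W_u$, and $I_w:=\{u\in U : w\in W_u\}$ is an interval of $U$ for each $w\in V(H_1)$.
\end{enumerate}
The graph $H_1$ is called the \emph{vortex}.
\end{definition}

A spanning subgraph of a nearly planar graph is again nearly planar. The next theorem refines one of Robertson, Seymour \& Thomas \cite{RST}; see also \cite[Chapter~12]{Diestel}.

\begin{theorem}[\cite{DT}]\label{thm DT}
Every graph with no $K_\omega$ minor has a tree-decomposition of finite adhesion whose torsos are nearly planar.
\end{theorem}

For Theorem~\ref{thm ex} we also need Halin's dichotomy between thick and thin ends.

\begin{theorem}[\cite{Halin}]\label{thm Halin}
Let $G$ be a locally finite graph with no $Q$ minor, and let $\chi$ be an end of $G$. Then there is a $d\in\N$ such that, for every finite $Z\subseteq V(G)$, there is a set $S$ of at most $d$ vertices for which the component of $G-S$ containing $\chi$ avoids $Z$.
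\end{theorem}

\section{Percolation up to finitely many flaws}\label{sec flaws}

In this section we reduce the goodness of a graph to that of its torsos. Fix $p\in(0,1)$.

Since we will reveal the percolation in stages, we allow a slightly more general model. Let $\Gamma$ be a locally finite graph and $R\subseteq V(\Gamma)$. The vertices in $R$ are open independently with probability $p$, and all other vertices are open. Ordinary site percolation is the case $R=V(\Gamma)$.

\begin{lemma}\label{lem fin}
Let $Z\subseteq V(\Gamma)$ be finite. In every configuration, $N(\Gamma)$ and $N(\Gamma-Z)$ are both zero, or both positive and finite, or both infinite. Each of these three events has probability $0$ or $1$.
\end{lemma}
\begin{proof}
Only finitely many clusters meet $Z$. As $Z$ is incident with finitely many edges, deleting $Z$ breaks each of them into finitely many pieces, one of which is infinite if and only if the cluster was. This proves the first assertion. It follows that the three events do not depend on the states of any finite set of vertices, so Kolmogorov's zero-one law applies.
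\end{proof}

Call $X\subseteq V(\Gamma)$ \emph{heavy} if $\Gamma[X]$ almost surely has an infinite cluster. If $X$ is not heavy, then by Lemma~\ref{lem fin} it almost surely has none.

\begin{definition}
A sequence $(X_n)_{n\in\N}$ of vertex sets \emph{escapes} if each vertex lies in only finitely many $X_n$. It is \emph{narrow} if $\partial X_n\subseteq R$ for all $n$, and $\sup_n|\partial X_n|<\infty$.
\end{definition}

Outside the planar case, the following lemma is our only source of infinitely many infinite clusters.

\begin{lemma}\label{lem escape}
If $\Gamma$ has a narrow, escaping sequence of heavy sets, then $N(\Gamma)=\infty$ almost surely.
\end{lemma}
\begin{proof}
Let $(X_n)$ be such a sequence, with $|\partial X_n|\le k$, and start with $Z=\emptyset$. Call a vertex outside $Z$ \emph{critical} if it lies in infinitely many of the sets $\partial X_n$. If there is one, add it to $Z$, keep only those $X_n$ with this vertex in $\partial X_n$, and repeat. After at most $k$ rounds no critical vertex is left. We can then greedily choose a subsequence in which the sets $\partial X_n\sm Z$ are pairwise disjoint. As the sequence escapes, we may also assume that every $X_n$ avoids $Z$.

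The events that all of $\partial X_n\sm Z$ is closed are independent, and each has probability at least $(1-p)^k$. So almost surely infinitely many of them occur. Whenever one occurs, the clusters of $\Gamma[X_n]$ are clusters of $\Gamma-Z$, and almost surely one of them is infinite. No cluster is contained in infinitely many $X_n$. Hence $N(\Gamma-Z)=\infty$, and Lemma~\ref{lem fin} completes the proof.
\end{proof}

\begin{lemma}\label{lem end}
Let $Z_1\subseteq Z_2\subseteq\cdots$ be finite sets with union $V(\Gamma)$. If $V(\Gamma)$ is heavy, then there are heavy sets $D_1\supseteq D_2\supseteq\cdots$ such that $D_n$ is the vertex set of a component of $\Gamma-Z_n$.
\end{lemma}
\begin{proof}
Put $D_0=V(\Gamma)$. If $D_{n-1}$ is heavy, then so is $D_{n-1}\sm Z_n$ by Lemma~\ref{lem fin}. This set induces countably many components, so one of them is heavy.
\end{proof}

We can now pass from the torsos to the whole graph.

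\begin{proposition}\label{prop tree}
Let $G$ be a locally finite graph with a tree-decomposition $(V_t)_{t\in T}$ of finite adhesion. If every locally finite spanning subgraph of every torso is $p$-good, then so is $G$.
\end{proposition}
\begin{proof}
Suppose not. By Lemma~\ref{lem fin} we have $1\le N(G)<\infty$ almost surely.

Choose a root of $T$. For $t\in T$, let $X_t$ be the set of vertices that occur only in parts indexed by $t$ or its descendants. The set of the root is $V(G)$, which is heavy. If $t$ has parent $s$, then $X_t$ is a union of components of $G-(V_s\cap V_t)$. Thus $\partial X_t\subseteq V_s\cap V_t$, and $N(G[X_t])<\infty$ almost surely by Lemma~\ref{lem fin}.

Starting at the root, move to a child with a heavy set for as long as possible. If this produces a ray $t_0t_1\ldots$ of $T$, then $(X_{t_n})$ escapes, and by finite adhesion it has a narrow subsequence. This contradicts Lemma~\ref{lem escape}. So we stop at a node $t$ such that
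\begin{equation}\label{eq t}
1\le N(G[X_t])<\infty \quad\text{almost surely,}
\end{equation}
while $X_c$ is not heavy for any child $c$ of $t$.

The set $Y:=X_t\sm V_t$ is the disjoint union of these $X_c$. Only countably many of them are non-empty, and no edge joins two of them. Hence almost surely all clusters of $G[Y]$ are finite. Fix a configuration on $Y$ with this property. Define a graph $H$ on $V_t$ by joining two vertices of $X_t\cap V_t$ if they are adjacent in $G$, or if both have a neighbour in the same cluster of $G[Y]$. In the second case they lie in $V_t\cap V_c$ for some child $c$, so $H$ is a spanning subgraph of the torso at $t$. It is locally finite, since $G$ is and the clusters of $G[Y]$ are finite.

For every configuration on $V_t$, the clusters of $G[X_t]$ that meet $V_t$ arise from clusters of $H$ by attaching finitely many vertices of $Y$ to each vertex. The other clusters of $G[X_t]$ are finite, and the vertices in $V_t\sm X_t$ are isolated in $H$. Thus $N(G[X_t])=N(H)$. The states on $V_t$ are independent of those on $Y$, and $H$ is $p$-good. By Fubini's theorem the event in \eqref{eq t} has probability $0$, a contradiction.
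\end{proof}

\section{Vortices}\label{sec vortex}

This section contains the main step of the proof of Theorem~\ref{main}:

\begin{proposition}\label{prop np}
Every locally finite, nearly planar graph is $p$-good for every $p\le 1/2$.
\end{proposition}

We first describe what is left of such a graph once the percolation outside the vortex has been revealed. Let $\Gamma$ and $R$ be as in Section~\ref{sec flaws}. The components of $\Gamma-R$ are called \emph{islands}; they consist of open vertices. The \emph{attachments} of an island $C$ are the elements of $A(C):=\partial C\subseteq R$.

\begin{definition}\label{def system}
We call $(\Gamma,R)$ a \emph{vortex system} if a subset $U$ of $R$ is identified with a subset of $\Circ$, and each $w\in R$ is assigned a non-empty, closed, connected set $J_w\subseteq\Circ$, so that for some $k\in\N$:
\begin{enumerate}
\item[(V1)] adjacent vertices $w,w'\in R$ satisfy $J_w\cap J_{w'}\ne\emptyset$, and each point of $\Circ$ lies in $J_w$ for at most $k$ vertices $w$;
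\item[(V2)] $A(C)\subseteq U$ for every island $C$, and $u\in J_u$ for every $u\in U$;
\item[(V3)] no two distinct islands $C,C'$ \emph{cross}: there are no distinct points $u,v,u',v'$, in this cyclic order, with $u,u'\in A(C)$ and $v,v'\in A(C')$.
\end{enumerate}
\end{definition}

Four distinct points keep their cyclic order under small perturbations. So (V3) remains true if we replace $A(C)$ and $A(C')$ by their closures in $\Circ$, and we will use it in this form.

Let $E\subset\Circ$ be finite, and let $B$ be a union of components of $\Circ\sm E$. We call $(B,E)$ a \emph{window} if every island with an attachment in $B$ has all its attachments in $B\cup E$. Let $X(B)$ consist of the vertices $w\in R$ with $J_w\subseteq B$, together with all vertices of the islands that have an attachment in $B$.

\begin{lemma}\label{lem window}
If $(B,E)$ is a window, then every $y\in\partial X(B)$ lies in $R$, and $J_y$ meets $E$. In particular, $|\partial X(B)|\le k|E|$.
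\end{lemma}
\begin{proof}
Let $x\in X(B)$ be a neighbour of $y$. If $y$ lay in an island $C$, then $x$ would lie in $R$ and be an attachment of $C$. By (V2) we would have $x\in J_x\subseteq B$, and hence $y\in X(B)$. So $y\in R$.

If $x\in R$, then $J_y$ meets $J_x\subseteq B$. If $x$ lies in an island, then $y\in B\cup E$, and $y\in J_y$. In both cases the connected set $J_y$ meets $B\cup E$ and is not contained in $B$. Hence it meets $E$.
\end{proof}

Our next lemma finds windows that close in on a point $z\in\Circ$ from one side. We parametrise $\Circ\sm\{z\}$ by $(0,1)$, in either direction, so that $0$ and $1$ both stand for $z$. If an island $C$ has an attachment other than $z$, its \emph{span} is the interval $[a,b]$, where $a$ and $b$ are the infimum and the supremum of $A(C)\sm\{z\}$ in this parametrisation. We say that $C$ \emph{straddles} the points of $(a,b)$.

\begin{lemma}\label{lem shrink}
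Suppose that no span contains $1$. Then there are windows $(B_n,E_n)$, $n\in\N$, such that each $B_n$ contains an interval $(b_n,1)$ with $b_n<1$, and the sequence $(X(B_n))$ is narrow and escapes.
\end{lemma}
\begin{proof}
We will find windows with $|E_n|\le4$ and $(b_n,1)\subseteq B_n$, such that
\begin{equation}\label{eq out}
\text{each point of $\textstyle\bigcup_m B_m$ lies in $B_n\cup E_n$ for only finitely many $n$.}
\end{equation}
Then $(X(B_n))$ is narrow by Lemma~\ref{lem window}. To see that it escapes, consider a vertex of $X(B_m)$. If it lies in $R$, apply \eqref{eq out} to a point of its set $J_w$. Otherwise apply \eqref{eq out} to an attachment of its island in $B_m$.

If there are points $b_n\to1$ in $(0,1)$ that no island straddles, then we can take $B_n=(b_n,1)$ and $E_n=\{b_n,z\}$. So assume that for some $y\in(0,1)$ every point of $[y,1)$ is straddled.

Two islands that straddle a common point have nested spans. Indeed, otherwise their spans $[a,b]$ and $[a',b']$ would satisfy $a<a'<b<b'<1$, up to exchanging them, contrary to (V3). Let $\mathcal C$ be the set of islands that straddle $y$. Let $\ell$ be the infimum of the left ends of their spans, and $r$ the supremum of the right ends. We claim that
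\begin{equation}\label{eq lr}
\text{no island straddles $\ell$ or $r$.}
\end{equation}
Suppose that $C'$, with span $[a',b']$, straddles $r$. Pick $C\in\mathcal C$ with a span $[a,b]$ such that $b>a'$. Both islands straddle the points between $\max\{a',y\}$ and $b$, so their spans are nested. As $b'>r\ge b$, the span of $C'$ contains that of $C$. Hence $C'\in\mathcal C$, contradicting $b'>r$. The argument for $\ell$ is symmetric, and \eqref{eq lr} follows.

Since $r>y$, the choice of $y$ now forces $r=1$. The spans in $\mathcal C$ are nested, so we can choose $C_n\in\mathcal C$ with spans $[a_n,b_n]$ such that $a_n\to\ell$ and $b_n\to1$. Put
\[
B_n=(\ell,a_n)\cup(b_n,1),\qquad E_n=\{z,\ell,a_n,b_n\},
\]
where the first interval may be empty. Then \eqref{eq out} holds.

It remains to check that $(B_n,E_n)$ is a window. Suppose that an island $C$ has attachments $u\in B_n$ and $v\notin B_n\cup E_n$. Then $C\ne C_n$, because $u$ lies outside the span of $C_n$. If $v\in(0,\ell)$, then $C$ straddles $\ell$, contrary to \eqref{eq lr}. Otherwise $v\in(a_n,b_n)$. But then $a_n,v,b_n,u$ are distinct points in this cyclic order, contrary to (V3).
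\end{proof}

\begin{lemma}\label{lem system}
Let $p\in(0,1)$, and let $(\Gamma,R)$ be a vortex system with either no infinite island or infinitely many. Then almost surely $N(\Gamma)\in\{0,\infty\}$.
\end{lemma}
\begin{proof}
We may assume that $V(\Gamma)$ is heavy. By Lemma~\ref{lem escape}, it suffices to find a narrow, escaping sequence of heavy sets.

\medskip\noindent
\emph{Case 1: all islands are finite.} Let $D_1\supseteq D_2\supseteq\cdots$ be as in Lemma~\ref{lem end}. Each $D_n$ is infinite and connected, so it contains a vertex $w_n\in R$. Pick $t_n\in J_{w_n}$. The sets $D_n$ escape, so by (V1) no point occurs as $t_n$ infinitely often. Passing to a subsequence, we may assume that $t_n$ converges to a point $z$ from one side, and we parametrise $\Circ\sm\{z\}$ so that $t_n\to1$. Every island has finitely many attachments, so Lemma~\ref{lem shrink} applies and provides windows $(B_m,E_m)$.

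Fix $m$. For large $n$ we have $t_n\in B_m$, and $D_n$ avoids the finitely many vertices $w$ for which $J_w$ meets $E_m$. Hence $J_{w_n}\subseteq B_m$, and so $w_n\in X(B_m)$. By Lemma~\ref{lem window}, the connected set $D_n$ avoids $\partial X(B_m)$, whence $D_n\subseteq X(B_m)$. Thus every $X(B_m)$ is heavy, as required.

\medskip\noindent
\emph{Case 2: there are infinitely many infinite islands.} Any set containing an infinite island is heavy. If infinitely many infinite islands have at most two attachments, then they form the desired sequence. So let $C_1,C_2,\ldots$ be distinct infinite islands with at least three attachments each, and pick $t_i\in A(C_i)$. As $\Gamma$ is locally finite, no point occurs as $t_i$ infinitely often. As before, we may assume that $t_i\to1$ in a suitable parametrisation.

If no span contains $1$, then each of the sets $X(B_n)$ of Lemma~\ref{lem shrink} contains some $C_i$, and we are done. So suppose that the attachments of an island $C^*$ accumulate at $1$. We may assume that $C^*$ is not among the $C_i$. Call the components of $\Circ\sm\cls{A(C^*)}$ \emph{gaps}. By (V3), each gap $B$ forms a window with its two endpoints. It follows that the sets $X(B)$ of distinct gaps are disjoint, and by Lemma~\ref{lem window} they satisfy $|\partial X(B)|\le 2k$ and $\partial X(B)\subseteq R$.

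Each $C_i$ has an attachment in a gap. For otherwise, three of its attachments lie in the infinite set $\cls{A(C^*)}$. Choose a fourth point $v'$ of this set, and name the three attachments so that $u,v,u',v'$ is the cyclic order. Then $u,u'\in A(C_i)$ and $v,v'\in\cls{A(C^*)}$, contrary to (V3).

So for each $i$ there is a gap $B$ with $C_i\subseteq X(B)$, and then $t_i\in\cls B$. The closure of a gap contains only finitely many $t_i$, since both the $t_i$ and the attachments of $C^*$ accumulate at $1$. Hence $X(B)$ is heavy for infinitely many gaps $B$, and these sets form the desired sequence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop np}]
Let $H$ be locally finite and nearly planar. By Lemma~\ref{lem fin} we may delete the finitely many exceptional vertices, so assume that $H=H_0\cup H_1$ as in Definition~\ref{def np}. Put $R=V(H_1)$. The graph $H-R$ is planar, so by Theorem~\ref{planar} it almost surely has no infinite cluster or infinitely many. Fix a configuration on $H-R$ with this property.

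Obtain $\Gamma$ from $H$ by deleting the closed vertices of $H-R$, and subdividing once each edge of $H_0$ that has both end-vertices in $U$. Declare the subdividing vertices open. Then $N(\Gamma)=N(H)$ for every configuration on $R$. The islands of $(\Gamma,R)$ are the clusters of $H-R$ and the subdividing vertices. By Lemma~\ref{lem system} and Fubini's theorem, it only remains to show that $(\Gamma,R)$ is a vortex system.

Parametrise $\Circ$ by $[0,1]$, starting and ending at the point where it was cut in Definition~\ref{def np}. For $w\in R$, let $J_w$ be the image of $[\inf I_w,\sup I_w]$. Then (V2) is immediate. Condition (V3) holds because two disjoint arcs in the disc cannot join interleaved pairs of boundary points. Every edge of $\Gamma[R]$ is an edge of $H_1$, so it lies in some $W_u$, and this gives the first half of (V1).

For the second half, fix $x\in[0,1]$, and consider the vertices $w$ with $\inf I_w\le x\le\sup I_w$. If $I_w$ contains a point $y_w>x$, then it contains all of $U\cap(x,y_w]$. Any finitely many such vertices thus lie in a common set $W_u$, namely the one indexed by their least $y_w$. So there are at most $k$ of them. Likewise, at most $k$ of our vertices have a point less than $x$ in $I_w$, and at most $k$ have $I_w=\{x\}$. For $x\in\{0,1\}$ only one of these three types occurs. Hence (V1) holds with $3k$ in place of $k$.
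\end{proof}

\section{The excluded minors of $\mathcal G_p$}\label{sec proof}

We now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{main}]
The case $p=0$ is trivial. Otherwise, take the tree-decomposition of $G$ provided by Theorem~\ref{thm DT}. Every locally finite spanning subgraph of one of its torsos is nearly planar, and hence $p$-good by Proposition~\ref{prop np}. So $G$ is $p$-good by Proposition~\ref{prop tree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm ex}]
Let $0<p\le1/2$. Theorem~\ref{main} gives $\forb{K_\omega}\subseteq\mathcal G_p$. For the converse, take disjoint sets $L_1,L_2,\ldots$ with $|L_n|=n$, and join all of $L_n$ to all of $L_{n+1}$. This is a locally finite subgraph of $K_\omega$. By the Borel--Cantelli lemma, all but finitely many $L_n$ contain an open vertex, so there is exactly one infinite cluster. Hence no graph in $\mathcal G_p$ has a $K_\omega$ minor.

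\medskip
Now let $1/2<p<1$, and let $G$ be locally finite with no $Q$ minor. If $V(G)$ is not heavy, then $G$ is $p$-good. Otherwise, take $Z_n$ and $D_n$ as in Lemma~\ref{lem end}. As $G$ is locally finite, it has an end $\chi$ whose rays have a tail in every $D_n$. Apply Theorem~\ref{thm Halin} to $\chi$ and $Z_n$, and let $X_n$ be the vertex set of the resulting component. The sequence $(X_n)$ is narrow and escapes. Each $X_n$ contains $D_m$ for large $m$, and is therefore heavy. By Lemma~\ref{lem escape}, $G$ is $p$-good. Thus $\forb{Q}\subseteq\mathcal G_p$.

For the converse, let $Q'$ be obtained from $Q$ by adding all diagonals from $(i+1,j)$ to $(i,j+1)$. This is a sector of the triangular lattice. It is a minor of $Q$, with $\{(2i+j,j),(2i+j+1,j)\}$ as the branch set of $(i,j)$. For $p>1/2$, the probability that a $4a\times a$ box of the triangular lattice has no open crossing in the long direction decays exponentially in $a$ \cite{Kesten}. So almost surely, for all large $n$, both
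\[
[0,2^{n+2}]\times[2^n,2^{n+1}] \qquad\text{and}\qquad [2^n,2^{n+1}]\times[0,2^{n+2}]
\]
have such crossings. These crossings belong to one infinite cluster. The $n$th pair separates $[0,2^n)^2$ from infinity in $Q'$, so there is no other infinite cluster. Hence no graph in $\mathcal G_p$ has a $Q$ minor.
\end{proof}

Benjamini \& Schramm \cite[Conjecture~7]{BS96} also predicted a phase with infinitely many infinite clusters for planar graphs of minimum degree at least $7$; see \cite{HP,GHZ,Li}. We obtain such a phase for any excluded finite minor.

\begin{corollary}
For every finite graph $H$ there is a $d$ such that every connected, locally finite graph $G$ with minimum degree at least $d$ and no $H$ minor has $p_c<1/2$, and almost surely has infinitely many infinite clusters for each $p\in(p_c,1/2]$.
\end{corollary}
\begin{proof}
By a theorem of Mader \cite{Mader}, there is a $c>0$ such that every graph on $n$ vertices with no $H$ minor has at most $cn$ edges. Let $d>4c$. Every finite $S\subseteq V(G)$ satisfies $d|S|/2\le c(|S|+|\partial S|)$. Thus $h:=\inf_S|\partial S|/|S|>1$, where $S$ ranges over the non-empty finite sets. By \cite[Theorem~2]{BS96} we have $p_c\le 1/(1+h)<1/2$, and Theorem~\ref{main} applies.
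\end{proof}

\section{Finite graphs}\label{sec finite}

To deduce Corollary~\ref{cor fin} from Theorem~\ref{main} we have to rule out infinitely many infinite clusters. We do so with the argument of Burton \& Keane \cite{BK}, as in the planar case \cite{GHZ}.

Write $B_s(v)$ for the ball of radius $s$ around $v$. A random rooted, connected, locally finite graph $(G,\rho)$ is the \emph{local limit} of finite graphs $G_n$ if, for every $s$, the ball of radius $s$ around a uniformly random vertex of $G_n$ converges in distribution to $B_s(\rho)$ \cite{BS01}. The following lemma is obtained by Frederickson's recursion \cite{Fred}.

\begin{lemma}\label{lem div}
For every finite graph $H$ and every $\delta>0$ there is an $r$ such that every graph $F$ on $n$ vertices with no $H$ minor is a union of subgraphs $F_j$, each with fewer than $r$ vertices, such that $\sum_j|V(F_j)|\le(1+\delta)n$.
\end{lemma}
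\begin{proof}
By the separator theorem of Alon, Seymour \& Thomas \cite{AST}, $F$ is the union of two subgraphs with at most $2n/3+c\sqrt n$ vertices each and at most $c\sqrt n$ common vertices, where $c$ depends only on $H$. If $r$ is large and $n\ge r$, then both have at most $3n/4$ vertices. Keep splitting until all pieces have fewer than $r$ vertices. By induction on $m$, if $n<r(4/3)^m$ then the orders of the final pieces sum to at most
\[
n\prod_{i=0}^{m-1}\Bigl(1+\frac{c}{\sqrt{r(4/3)^i}}\Bigr).
\]
For large $r$ this product is at most $1+\delta$, whatever $m$ is.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor fin}]
Let $(G,\rho)$ be the local limit of graphs $G_n$ with no $H$ minor, and let $0<p\le 1/2$. Almost surely $G$ has no $H$ minor, since each of its balls occurs in some $G_n$. If (i) fails, then by Theorem~\ref{main} we have $N(G)=\infty$ with positive probability.

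There are then $s$ and $M$ such that, with positive probability, $|B_{2s}(\rho)|\le M$ and three infinite clusters of $G-B_s(\rho)$ have a neighbour in $B_s(\rho)$. Given $G$, this event is independent of the states in $B_s(\rho)$. So with some probability $c>0$ it occurs and all of $B_s(\rho)$ is open.

Call a vertex $v$ an \emph{$r$-fork} if $|B_{2s}(v)|\le M$, all of $B_s(v)$ is open, and the subgraph induced by $B_{s+r}(v)\sm B_s(v)$ has three distinct clusters that each contain vertices at distances $s+1$ and $s+r$ from $v$. For every $r\ge1$, the root $\rho$ is an $r$-fork with probability at least $c$. This is a local property, so the expected proportion of $r$-forks in $G_n$ is at least $c/2$ for large $n$.

Apply Lemma~\ref{lem div} with $\delta<c/(6M)$ to obtain $r$, and let $F=G_n$. We reach a contradiction by showing that
\begin{equation}\label{eq forks}
\text{in every configuration, $F$ has at most $3M\delta|V(F)|$ $r$-forks.}
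\end{equation}
Call a vertex \emph{shared} if it lies in more than one of the pieces $F_j$. There are at most $\delta|V(F)|$ shared vertices, and at most $2\delta|V(F)|$ if each is counted once for every piece containing it.

Choose a maximal set of $r$-forks whose balls of radius $s$ are pairwise disjoint. Every $r$-fork is within distance $2s$ of a chosen one, so it suffices to show that at most $3\delta|V(F)|$ were chosen. At most $\delta|V(F)|$ of the chosen balls contain a shared vertex; discard these. Each remaining ball $B_s(v)$ lies, with all its incident edges, in a single piece $F_j$. Let $K$ be the cluster of $F_j$ that contains it.

As $K$ has fewer than $r$ vertices, it lies within distance less than $r$ from $v$. The three clusters witnessing that $v$ is an $r$-fork contain paths from distance $s+1$ to distance $s+r$. Each of these paths starts in $K$ and leaves it, so it passes through a shared vertex of $K$. Hence three distinct components of $K-B_s(v)$ contain a shared vertex.

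Contract every remaining ball in $K$ to a single vertex, and take a minimal tree containing the shared vertices of $K$. Every contracted ball has degree at least $3$ in this tree, and every leaf is shared. So $K$ contains no more balls than shared vertices. Summing over all clusters of all pieces, we find that at most $2\delta|V(F)|$ balls remained. This proves \eqref{eq forks}, and hence (i).

\medskip
If (ii) fails, let $G_m$ be a counterexample for $m$. As the degrees are bounded, a subsequence of $(G_m)$ has a local limit $(G,\rho)$. For each fixed $m$, having a cluster of order greater than $m$ is a local property of a vertex, so $\rho$ has it with probability at least $\delta$. The cluster of $\rho$ is therefore infinite with probability at least $\delta$, contrary to (i).
\end{proof}

\section{Intersections of random walks}\label{sec walk}

In this section we prove Theorem~\ref{thm walk}. As in the planar proof of \cite{BCG}, we play a zero-one law against the symmetry between independent walks. The cyclic order used there is replaced by a version of the ray graphs of Bowler et al.\ \cite{Ubiq}. The minor is then built by the greedy argument of \cite[Section~4]{Geo}: what no finite set can block can be found again and again, disjointly.

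Call a measurable set of $k$-tuples of infinite walks \emph{invariant} if membership in it is unaffected by deleting the first step of any one of the walks. The following fact is standard.

\begin{lemma}\label{lem 01}
If $G$ is Liouville, then every invariant event for $k$ independent random walks has probability $0$ or $1$, and this value does not depend on their starting vertices.
\end{lemma}
\begin{proof}
For $k=1$, the probability of the event is a bounded harmonic function of the starting vertex. It is therefore constant, and by L\'evy's zero-one law the constant is $0$ or $1$. For $k>1$, fix all walks but the first. The resulting section has probability $0$ or $1$, and the set of $(k-1)$-tuples for which it has probability $1$ is invariant. Now use induction and Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm walk}]
The statement is clear if $G$ is recurrent, so assume that it is transient. Run independent random walks from a common vertex, and let $Y_1,Y_2,\ldots$ be the sets of vertices they visit. The event that two walks have infinitely many common vertices is invariant. So if the theorem fails, then by Lemma~\ref{lem 01} almost surely $Y_i\cap Y_j$ is finite for all $i\ne j$. We will find a $K_\omega$ minor.

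For distinct $i,j\le k$, let $A^k_{ij}$ be the event that for every finite $Z\subseteq V(G)$ there is a path in $G-Z$ that meets $Y_i$ and $Y_j$, and none of the other sets $Y_1,\ldots,Y_k$. We claim that
\begin{equation}\label{eq all}
\text{every event $A^k_{ij}$ has probability $1$.}
\end{equation}
These events are invariant, as $Z$ can absorb the initial vertices of the walks. For fixed $k$ they are equally likely, by symmetry. So by Lemma~\ref{lem 01} it suffices to show that almost surely one of them occurs.

By transience, for each finite $Z$ every walk eventually stays in one component of $G-Z$. By Lemma~\ref{lem 01} this component is deterministic, so it is the same for all walks. Suppose that $Z$ contains the pairwise intersections of $Y_1,\ldots,Y_k$, and take a shortest path in $G-Z$ that joins two distinct sets among them. This path meets none of the other sets. As $Z$ runs through an increasing sequence exhausting $V(G)$, some pair $i,j$ arises infinitely often in this way, and then $A^k_{ij}$ occurs. This proves \eqref{eq all}.

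\medskip
Fix a realisation in which all walks are transient, their pairwise intersections are finite, and all $A^k_{ij}$ occur. For $k=1,2,\ldots$ we choose the vertex set $T_k$ of a tail of the $k$th walk, and a finite $T_i$--$T_k$ path $P_{ik}$ for each $i<k$.

First choose $T_k$ so that it avoids $Y_1,\ldots,Y_{k-1}$ and all paths chosen so far. This only requires avoiding a finite set, so it is possible by transience. Then for $i=1,\ldots,k-1$ in turn, apply $A^k_{ik}$ with $Z$ consisting of the vertices of all paths chosen so far and the finite sets $Y_j\sm T_j$, $j\le k$. The resulting path contains a $T_i$--$T_k$ path $P_{ik}$ with no inner vertex in $T_1\cup\dots\cup T_k$.

The sets $T_k$ are connected and pairwise disjoint. The paths $P_{ik}$ are pairwise disjoint, and their inner vertices avoid all the sets $T_j$. Adding to each $T_k$ the inner vertices of the paths $P_{ik}$, $i<k$, we obtain the branch sets of a $K_\omega$ minor of $G$, a contradiction.
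\end{proof}

\section{Final remarks}\label{final}

Local finiteness cannot be dropped from Theorem~\ref{main}: an infinite star has exactly one infinite cluster with probability $p$.

The planar theorem of \cite{GHZ} holds for every tail trivial, positively associated site percolation in which the open vertices are stochastically dominated by the closed ones. Our proof uses independence, both to reveal the configuration in stages and in Lemma~\ref{lem escape}, and it does not reach this generality.

\begin{question}
Does Theorem~\ref{main} hold for all such percolation processes?
\end{question}

Corollary~\ref{cor fin}(ii) was obtained by compactness, and so it comes with no bound on $m$.

\begin{question}
For fixed $H$ and $\Delta$, can $m$ be taken to be polynomial in $1/\delta$?
\end{question}

\end{document}
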